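\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainagain}{Theorem \ref{main}}
\newtheorem*{coroneagain}{Corollary \ref{cor_comm}}
\newtheorem*{cortwoagain}{Corollary \ref{cor_dim}}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\Oh}{{\mathcal O}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\im}{\sqrt{-1}}

\title{Almost unramified correspondences between\\
transcendental curves are unramified.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two complex curves of genus at least~$2$, not both defined over $\Qb$,
have common covers with an arbitrarily small proportion of ramification
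only if they have a common unramified cover. We prove this by means of a
gap theorem for correspondences. We also prove Vojta's inequality, with
constant $1+1/(3g-3)$, for all curves in a product of any number of very
general curves of genus at least~$g$.
\end{abstract}

Two compact Riemann surfaces $C_1$, $C_2$ of genus at least $2$ are
{\it commensurable} if they have a common finite unramified cover. Most
pairs are not, and one may ask whether every pair is approximately so. If
we keep the covers unramified and allow a small distortion of the complex
structure, the answer is yes: this is the Ehrenpreis conjecture, proved by
Kahn and Markovi\'c~\cite{KM}. The algebraic form of the problem keeps the
maps holomorphic and allows a little ramification. Given a curve $Y$ and
non-constant maps $f_i:Y\to C_i$ with ramification divisors $R_i$, put
$$
r(Y)=\frac{\deg R_1+\deg R_2}{2g(Y)-2}.
$$
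Can $r(Y)$ be made arbitrarily small? The case $r(Y)=0$ was studied by
Mochizuki~\cite{Mochizuki}. The variant in which one map is unramified and
the other is arbitrary was studied by Bogomolov and Tschinkel~\cite{BT} and
by Markovi\'c~\cite{Markovic}.

The question is also one about the constant in the geometric form of
Vojta's conjecture. For a smooth projective variety $X$ of general type,
let $a(X)$ be the infimum of the numbers $a$ such that
$$
K_X\cdot Z\le a\,(2g(Z)-2)
$$
for all irreducible curves $Z$ not contained in some proper closed subset.
Here $g(Z)$ is the geometric genus. For curves of bounded gonality,
Vojta~\cite{Vojta} predicts that any $a>1$ will do up to an additive
constant, and Yamanoi~\cite{Yamanoi} proved the analogue in Nevanlinna
theory for varieties of maximal Albanese dimension. For smooth curves on a
minimal surface, Miyaoka~\cite{Miyaoka} obtained any $a>3/2$, again up to
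an additive constant. Without such restrictions, Autissier, Chambert-Loir
and Gasbarri~\cite{ACG} showed that $a(X)$ can be as large as $\dim X$.

If $X$ is a product of $k$ curves of genus at least $2$, the Hurwitz
formula gives $a(X)\le k$. Hecke correspondences give equality for the
square of a Shimura curve. To our knowledge, the bound $k$ has not been
improved for any product with $k\ge2$, and no pair of curves was known for
which $r$ is bounded away from zero. We settle both points for all curves
except those defined over $\Qb$.

\begin{thm}\label{main}
  Let $C_1$ and $C_2$ be smooth projective complex curves of genus at
  least $2$, not both definable over $\Qb$. There is an $\varepsilon>0$
  such that every irreducible curve $Z\subset C_1\times C_2$ satisfies
  $$
  K_{C_1\times C_2}\cdot Z\le(2-\varepsilon)(2g(Z)-2),
  $$
  with finitely many exceptions. The normalisation of each exception is
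  a finite unramified cover of both factors.
\end{thm}

\noindent
This has the following consequences.

\begin{cor}\label{cor_comm}
  Two curves of genus at least $2$, not both definable over $\Qb$, have
  common covers $Y$ with $r(Y)$ arbitrarily small if and only if they are
  commensurable.
\end{cor}

\begin{cor}\label{cor_dim}
  Let $X$ be a product of $k\ge2$ curves of genus at least $2$. If
  $a(X)=k$, then every factor is definable over $\Qb$.
\end{cor}

For very general curves we obtain explicit constants, which tend to
Vojta's constant $1$ as the genus grows. The first one does not depend on
the dimension and needs no exceptional set.

\begin{thm}\label{explicit}
  Let $g\ge2$.
  \begin{enumerate}
  \item If $(C_1,\dots,C_k)$ is a very general tuple of curves of genera
  at least $g$, then every irreducible curve $Z$ in
  $X=C_1\times\dots\times C_k$ satisfies
  $$
  K_X\cdot Z\le\Big(1+\frac1{3g-3}\Big)(2g(Z)-2).
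  $$
  \item If $C$ is a very general curve of genus $g$ and
  $f_1,\dots,f_k:Y\to C$ are distinct non-constant maps, then
  $$
  2g(Y)-2\ge(2g-1-k)\sum_{i}\deg f_i .
  $$
  \end{enumerate}
\end{thm}

After fixing notation, we show that a derivation of $\C$ forces a
cohomology class in the normal bundle of $Z$ to vanish. The idea of
bounding the genus by deforming a curve together with its ambient variety
is due to Clemens~\cite{Clemens} and Ein~\cite{Ein}. A slope computation
then gives Theorem~\ref{explicit}, in a sharper form which allows marked
points. For Theorem~\ref{main} we replace slopes by curvature. We find that
an almost unramified correspondence almost preserves a harmonic Beltrami
differential, and so lies close to finitely many unramified
correspondences. An intersection count shows that it is one of them.

\section{The normal bundle of a curve in a product.}

Abstract curves are smooth, connected and projective over $\C$. For a curve
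$C$ with a finite subset $B$, we write
$$
\Theta=T_C(-B),\qquad \chi(C,B)=-\deg\Theta=2g(C)-2+|B|.
$$
We omit $B$ when it is empty, and call $(C,B)$ {\em hyperbolic} if
$\chi(C,B)>0$.

Consider finitely many hyperbolic pairs $(C_i,B_i)$, with invariants
$\Theta_i$ and $\chi_i$, and non-constant maps $f_i:Y\to C_i$ of degrees
$m_i$. Let $S=\bigcup_i f_i^{-1}(B_i)$. The differentials of the $f_i$
give an injection of sheaves
$$
T_Y(-S)\longrightarrow T=\bigoplus_i f_i^*\Theta_i .
$$
Let $L\subset T$ be the saturation of its image. We call $N=T/L$ the
{\em normal bundle}. As $\deg L\ge-\chi(Y,S)$, we have
\begin{equation}\label{adjunction}
\chi(Y,S)\ \ge\ \sum_i m_i\chi_i+\deg N .
\end{equation}

A {\em correspondence} between two unmarked curves $C_1$, $C_2$ of genus at
least $2$ is a triple $(Y,f_1,f_2)$ as above. The Hurwitz formula gives
\begin{equation}\label{hurwitz}
r(Y)=2-\frac{m_1\chi_1+m_2\chi_2}{\chi(Y)} .
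\end{equation}
If $Y$ is the normalisation of a curve $Z\subset C_1\times C_2$, the
numerator is $K_{C_1\times C_2}\cdot Z$. Replacing $Y$ by a cover does not
decrease $r(Y)$, and an unramified cover leaves it unchanged.

\section{Kodaira--Spencer classes.}

The {\em field of moduli} of a hyperbolic pair $(C,B)$, with $B$ ordered,
is the subfield of $\C$ given by the residue field of its point in the
coarse moduli space $M_{g,n}$ over $\Q$. It is algebraic exactly when the
pair is definable over $\Qb$. A tuple of curves is {\em very general} if
their fields of moduli generate a field of transcendence degree
$\sum(3g(C_i)-3)$. This excludes a countable union of proper subvarieties
of the product of the moduli spaces.

Let $\delta$ be a derivation of the field $\C$. Base change along the ring
homomorphism
$$
\C\to\C[t]/(t^2),\qquad c\mapsto c+t\,\delta(c),
$$
gives a first order deformation of $(C,B)$. Its class is the
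Kodaira--Spencer class $\kappa(\delta)\in H^1(C,\Theta)$, which is
$\C$-linear in $\delta$. The space $H^1(C,\Theta)$ is the tangent space to
the moduli stack, and in an \'etale chart $\kappa(\delta)$ is obtained by
applying $\delta$ to the coordinates of the point. Hence $\kappa(\delta)=0$
if and only if $\delta$ vanishes on the field of moduli.

We return to the setting of the previous section, and write $\kappa_i$ for
the Kodaira--Spencer map of $(C_i,B_i)$.

\begin{prop}\label{vanishing}
  For every derivation $\delta$ of $\C$, the class
  $(f_i^*\kappa_i(\delta))_i\in H^1(Y,T)$ maps to zero in $H^1(Y,N)$.
\end{prop}

\begin{proof}
Apply the base change to $(Y,S)$, to the pairs $(C_i,B_i)$ and to the maps
$f_i$. Each $f_i$ then extends to a map between the deformed pairs, with
the same multiplicities along the marked points. So $df_i$ carries the
Kodaira--Spencer class of $(Y,S)$ to $f_i^*\kappa_i(\delta)$. The class in
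question therefore comes from $H^1(Y,T_Y(-S))$, and the map
$T_Y(-S)\to N$ is zero.
\end{proof}

\section{Explicit inequalities.}

For a vector bundle $E$ on a curve, let $\mu_{\min}(E)$ be the least slope
of a non-zero quotient bundle. In characteristic $0$, finite pullbacks and
tensor products of semistable bundles are semistable
(see~\cite[\S6.4]{Lazarsfeld}). Thus $\mu_{\min}$ is multiplied by the
degree under pullback, and is additive on tensor products.

The next lemma is a variant of an argument used by Ein and
Lazarsfeld~\cite{EL} for Picard bundles. For $d\ge0$ and $\chi>0$, put
$$
w(d,\chi)=\min\Big(d,\ \frac{d\chi}{d+1}\Big).
$$

\begin{lem}\label{slope}
  Let $\Theta$ be a line bundle of degree $-\chi<0$ on a curve $C$, let
  $W\subset H^1(C,\Theta)$ be a subspace of dimension $d$, and let
  $$
  0\to\Theta\to E\to W\otimes\Oh_C\to0
  $$
  be the extension whose coboundary is the inclusion of $W$. Then
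  $\mu_{\min}(E)\ge w(d,\chi)-\chi$.
\end{lem}

\begin{proof}
By construction $H^0(E)=0$. Let $F\subset E$ be a subbundle of rank
$\rho\le d$. If $F$ contains $\Theta$, then $E/F$ is globally generated.
Its slope is then non-negative, which suffices.

Otherwise $F$ injects into $W\otimes\Oh_C$, and so into $\Oh_C^{\rho}$
after a general projection. The cokernel is a torsion sheaf of length
$-\deg F$. Since $H^0(F)=0$, this length is at least $\rho$. With
$q=d+1-\rho$, the slope of $E/F$ is therefore at least
$$
\frac{\rho-\chi}{q}=-1+\frac{d+1-\chi}{q}.
$$
This is monotonic in $q$, and its values at $q=1$ and $q=d+1$ are $d-\chi$
and $-\chi/(d+1)$. The smaller of the two is $w(d,\chi)-\chi$.
\end{proof}

\begin{thm}\label{abc}
  Let $(C_i,B_i)$, for $0\le i\le k$, be any hyperbolic pairs. Let $d_i$
  be the transcendence degree of the field generated by all their fields
  of moduli, over the subfield generated by those of index different
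  from~$i$. For non-constant maps $f_i:Y\to C_i$ of degrees $m_i$, and
  $S=\bigcup_i f_i^{-1}(B_i)$, we have
  $$
  2g(Y)-2+|S|\ \ge\ m_0\chi_0+\sum_{i=1}^k m_i\,w(d_i,\chi_i).
  $$
\end{thm}

\begin{proof}
Fix $i\ge1$. Let $W_i$ be the space of classes $\kappa_i(\delta)$, where
$\delta$ runs over the derivations with $\kappa_j(\delta)=0$ for all
$j\ne i$. It has dimension $d_i$. Let $E_i$ be the associated extension of
$W_i\otimes\Oh$ by $\Theta_i$.

The obstruction to extending $f_i^*\Theta_i\to N$ to $f_i^*E_i$ is the
induced map $W_i\to H^1(Y,N)$, which is zero by
Proposition~\ref{vanishing}. We choose an extension for each $i\ge1$. The
bundle $N$ has rank $k$, so the exterior product gives a map
$$
f_1^*E_1\otimes\dots\otimes f_k^*E_k\longrightarrow\det N .
$$
This map is not zero. Indeed, since $f_0$ is non-constant, the map
$\bigoplus_{i\ge1}f_i^*\Theta_i\to N$ is generically an isomorphism. By
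Lemma~\ref{slope},
$$
\deg N\ \ge\ \sum_{i\ge1}m_i\,\mu_{\min}(E_i)\ \ge\
\sum_{i\ge1}m_i\big(w(d_i,\chi_i)-\chi_i\big),
$$
and we conclude by~\eqref{adjunction}.
\end{proof}

\noindent
{\bf Remark.} Equality can occur for all $k$ and all $d_1,\dots,d_k$. Take
every $f_i$ to be the identity of $\PP^1$, and $B_0=\{0,1,\infty\}$. Let
$B_i$ consist of $B_0$ and $d_i$ further points, all of these further
points being algebraically independent. Both sides are then $1+\sum d_i$.

\begin{proof}[Proof of Theorem~\ref{explicit}]
For the first part, let $Y$ be the normalisation of $Z$, and discard the
factors on which it is constant. For each remaining factor we have
$d_i=3g(C_i)-3$ and $\chi_i=2g(C_i)-2$, so that
$$
w(d_i,\chi_i)=\frac{d_i}{d_i+1}\,\chi_i\ \ge\ \frac{3g-3}{3g-2}\,\chi_i .
$$
Theorem~\ref{abc}, with any of these factors in the role of $C_0$, gives
the inequality.

For the second part we may assume $k\ge2$. For all but finitely many
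$p\in C$, the divisor $D_p=\sum_i f_i^*p$ is reduced and each map
$f_i^*T_C\to N$ is non-zero at every point of $f_i^{-1}(p)$. For such $p$,
let $\xi_p\in H^1(C,T_C)$ be the coboundary of a non-zero polar part in
$T_C(p)|_p$. Since $C$ is very general, $\xi_p=\kappa(\delta)$ for some
$\delta$. By Proposition~\ref{vanishing}, the induced polar part in
$N(D_p)|_{D_p}$ has zero coboundary. It therefore comes from a section
$s_p$ of $N(D_p)$.

At a point of $f_i^{-1}(p)$, the leading coefficient of $s_p$ spans the
image of $f_i^*T_C$ in $N$. So the subbundle generically spanned by all the
$s_p$ contains this image at infinitely many points, and hence everywhere.
As this holds for each $i$, the subbundle is $N$, which has rank $k-1$.
Thus some $k-1$ of the $s_p$ have a non-zero exterior product. This gives
$\deg N\ge-(k-1)\sum m_i$, and we conclude by~\eqref{adjunction}.
\end{proof}

\section{A curvature estimate.}

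For two curves, Theorem~\ref{abc} adds nothing to the Hurwitz formula when
their fields of moduli have the same algebraic closure. To cover this case
we compare the Kodaira--Spencer classes of the two curves point by point.

Let $C_1$ and $C_2$ be as in Theorem~\ref{main}. We fix a derivation
$\delta$ such that $\kappa_1(\delta)$ and $\kappa_2(\delta)$ are not both
zero. Every curve is given its hyperbolic metric, with area form $\omega$.
Thus $\int_Y\omega_Y=2\pi\chi(Y)$, and the Chern curvature of $T_Y$,
multiplied by $\im$, is $-\omega_Y$. We write $\langle h\rangle$ for the
mean of a function $h$ on $Y$ with respect to $\omega_Y$.

Let $\nu_i$ be the harmonic $(0,1)$-form with values in $T_{C_i}$ which
represents $\kappa_i(\delta)$. It is a real analytic Beltrami differential,
and it is closed for the Chern connection. If $\nu=u\,d\bar z$ is a
$(0,1)$-form with values in a hermitian bundle, we put
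$$
[\nu]=|u|^2\,\im\,dz\wedge d\bar z .
$$
After multiplying $\delta$ by a small constant, we may assume that
$[\nu_i]\le\frac14\omega_{C_i}$ for $i=1,2$.

Let $(Y,f_1,f_2)$ be a correspondence. The pair
$\nu=(f_1^*\nu_1,f_2^*\nu_2)$ is a $(0,1)$-form with values in
$T=f_1^*T_{C_1}\oplus f_2^*T_{C_2}$. Let $\nu^\perp$ be its component
orthogonal to $L$, and define functions $a_1$, $a_2$, $e$ on $Y$ by
$$
f_i^*\omega_{C_i}=a_i\,\omega_Y,\qquad[\nu^\perp]=e\,\omega_Y .
$$
By the Schwarz--Pick lemma, $0\le a_i\le1$. Hence
$[\nu]\le\frac12\omega_Y$ and $0\le e\le\frac12$. The {\em defect} of the
correspondence is the non-negative function
$$
\Phi=(1-a_1)+(1-a_2)+e .
$$

\begin{prop}\label{defect}
  Every correspondence between $C_1$ and $C_2$ satisfies
  $\langle\Phi\rangle\le2\,r(Y)$.
\end{prop}

\begin{proof}
By~\eqref{hurwitz} we have $\langle2-a_1-a_2\rangle=r(Y)$, so we must show
that $\langle e\rangle\le r(Y)$.

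Let $V$ be the orthogonal sum of the smooth bundles $T$ and $\Oh_Y$, with
the holomorphic structure
$\bar\partial(v,c)=(\bar\partial v+c\,\nu,\bar\partial c)$. This is the
extension of $\Oh_Y$ by $T$ defined by $\nu$. Its Chern connection and
curvature are
$$
\begin{pmatrix}\nabla_T&\nu\\-\nu^*&d\end{pmatrix}
\qquad\mbox{and}\qquad
\Omega_V=\begin{pmatrix}\Omega_T-\nu\wedge\nu^*&0\\
0&-\nu^*\wedge\nu\end{pmatrix}.
$$
The off-diagonal terms vanish because $\nu$, being pulled back from
harmonic forms, is closed for $\nabla_T$. Moreover $\im\,\Omega_T$ is
diagonal, with entries $-a_i\omega_Y\ge-\omega_Y$. Writing
$\nu=u\,d\bar z$, we find that for $\xi=(v,c)$,
\begin{equation}\label{curvature}
(\im\,\Omega_V\xi,\xi)\ \ge\
-|v|^2\omega_Y+|(u,v)|^2\,\im\,dz\wedge d\bar z-|c|^2[\nu].
\end{equation}

By Proposition~\ref{vanishing}, the surjection from $T$ to the line bundle
$N$ extends to a holomorphic surjection $V\to N$. Give $N$ the quotient
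metric. Curvature increases in quotients (see~\cite[I.6]{Kobayashi}), so
$\im\,\Omega_N\ge(\im\,\Omega_V\xi,\xi)$ for a unit vector $\xi=(v,c)$
orthogonal to the kernel. The kernel contains $L$, so $v$ lies in the line
$L^\perp\subset T$. The middle term of~\eqref{curvature} is therefore
$|v|^2e\,\omega_Y$. Since $e\le\frac12$, we obtain
$$
\im\,\Omega_N\ \ge\ \Big(|v|^2(e-1)-\tfrac12|c|^2\Big)\omega_Y\ \ge\
(e-1)\,\omega_Y .
$$
Integration gives $\deg N\ge(\langle e\rangle-1)\chi(Y)$. On the other hand,
\eqref{adjunction} and~\eqref{hurwitz} give $\deg N\le(r(Y)-1)\chi(Y)$.
\end{proof}

We next describe a correspondence near a point where the defect is small.
Write $C_i=\D/\Gamma_i$, where $\D$ is the unit disc, and regard $\nu_i$ as
a $\Gamma_i$-invariant Beltrami differential on $\D$. Let $U\subset\D$ be
the hyperbolic ball of radius $1$ about $0$.

For $y\in Y$, choose a uniformisation $\D\to Y$ sending $0$ to $y$. The maps
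$f_i$ lift to maps $F_i:\D\to\D$, which we call {\em lifts at $y$}. Let
$\Psi(y)$ be the mean over $U$ of the pullback of $\Phi$. By Fubini's
theorem and the symmetry of the distance,
\begin{equation}\label{mean}
\langle\Psi\rangle=\langle\Phi\rangle\le2\,r(Y).
\end{equation}

\begin{lem}\label{limit}
  Let $Y_n$ be correspondences between $C_1$ and $C_2$, with points $y_n$
  such that $\Psi(y_n)\to0$. Choose lifts $F_{i,n}$ at $y_n$ such that the
  points $F_{i,n}(0)$ stay in a compact subset of $\D$. Along a
  subsequence, $F_{1,n}$ and $F_{2,n}$ converge locally uniformly to
  automorphisms $A_1$ and $A_2$ of $\D$, and the Beltrami differentials
  $A_1^*\nu_1$ and $A_2^*\nu_2$ are equal.
\end{lem}

\begin{proof}
By Montel's theorem a subsequence converges, with all derivatives, to
holomorphic maps $A_i:\D\to\D$. The integral of $1-a_i$ over $U$ tends to
$0$, so $A_i$ is isometric on $U$ and is an automorphism. In particular
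$(A_1,A_2)$ is an immersion. The functions $e$ then converge uniformly on
$U$ to the corresponding function for $(A_1,A_2)$, which must vanish. This
says that $\nu$ takes its values in the tangent line of the limit, that is,
$A_1^*\nu_1=A_2^*\nu_2$ on $U$. The equality extends to $\D$ by
analyticity.
\end{proof}

\begin{lem}\label{discrete}
  If a non-zero continuous Beltrami differential on $\D$ is invariant
  under a cocompact lattice, then its stabiliser in $\Aut(\D)$ is
  discrete.
\end{lem}

\begin{proof}
The stabiliser is closed, and its Lie algebra is normalised by the lattice.
The lattice is Zariski dense in the simple group
${\rm PSL}_2({\mathbb R})$, so the stabiliser is either discrete or the
whole group. But a general rotation about a point where the differential
is non-zero does not preserve it.
\end{proof}

\section{Correspondences close to a group of automorphisms.}

In this section $C=\D/\Gamma'$ is a curve of genus at least $2$, $G$ is a
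group of automorphisms of $C$, and $\Gamma\subset\Aut(\D)$ is the group of
all lifts of elements of $G$. Let $(Y,f_1,f_2)$ be a correspondence from
$C$ to itself. We say that $y\in Y$ is {\em $\eta$-good} if, for lifts
$F_1,F_2$ at $y$, there are $A\in\Aut(\D)$ and $\gamma\in\Gamma$ such that
$$
{\rm dist}(F_1,A)\le\eta\quad\mbox{and}\quad
{\rm dist}(F_2,\gamma A)\le\eta\quad\mbox{on }U.
$$
The image of $\gamma$ in $G$ may depend on $y$.

\begin{prop}\label{rigid}
  Let $Y_n$ be correspondences from $C$ to itself, and let $\eta_n\to0$.
  Suppose that the proportion of the area of $Y_n$ occupied by
  $\eta_n$-good points tends to $1$. Then for all large $n$ there is a
  $\sigma\in G$ with $f_2=\sigma f_1$ on $Y_n$.
\end{prop}

\begin{proof}
Suppose that the conclusion fails along a subsequence, and drop the index
$n$. Let $m=\deg f_1$. By Cauchy's estimates,
$f_1^*\omega_C=(1+o(1))\,\omega_Y$ uniformly at the good points. So the
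area of $Y$ is $O(m)$, and the points which are not good have area $o(m)$.

Let $\Delta_G\subset C\times C$ be the sum of the graphs of the elements of
$G$. We compute the degree $I$ of $(f_1,f_2)^*\Delta_G$ in two ways. Put
$$
\rho=\sum_{x\in C}(|G_x|-1),
$$
where $G_x$ is the stabiliser of $x$. The diagonal has self-intersection
$-\chi(C)$ and meets the other graphs transversally. Its intersection
number with $\Delta_G$ is therefore $\rho-\chi(C)$.

Represent the class of $\Delta_G$ by a smooth closed $2$-form $\alpha$
which is invariant under $1\times G$. The form
$\alpha_0=({\rm id},\sigma)^*\alpha$ on $C$ does not depend on
$\sigma\in G$, and its integral is $\rho-\chi(C)$. The difference
$(f_1,f_2)^*\alpha-f_1^*\alpha_0$ is $o(1)\,\omega_Y$ at the good points,
by Cauchy's estimates. It is $O(1)\,\omega_Y$ everywhere, by the
Schwarz--Pick lemma. Hence
\begin{equation}\label{upper}
I=m\,(\rho-\chi(C))+o(m).
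\end{equation}

By our assumption, $(f_1,f_2)^*\Delta_G$ is an effective divisor. So $I$ is
at least the number of pairs $(y,\sigma)\in Y\times G$ with
$f_2(y)=\sigma f_1(y)$. To find such pairs, fix $0<t<1/10$ such that the
closed balls of radius $2t$ about the points $x$ with $G_x\ne1$ are
embedded and disjoint. Let $U_x$ be the open ball of radius $t$ about such
a point.

Let $y$ be a good point with $f_1(y)\in U_x$. By Rouch\'e's theorem,
$A^{-1}F_1$ has a holomorphic inverse on the ball of radius $1/2$ about $0$
once $\eta_n$ is small. This gives a section $s:U_x\to Y$ of $f_1$ passing
through $y$, such that $f_2s$ is within $2\eta_n$ of some element
$\sigma_s\in G$. Distinct sections have disjoint images, and each image has
the same area for $f_1^*\omega_C$ as $U_x$ has for $\omega_C$. These images
cover $f_1^{-1}(U_x)$ up to a set of area $o(m)$. There are thus
$m-o(m)$ such sections.

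Take one of them, and take $\tau\in G_x$ with $\tau\ne1$. In a disc
coordinate $z$ centred at $x$, we have $\tau(z)=\zeta z$ with $\zeta\ne1$,
and
$$
\sigma_s^{-1}f_2s(z)-\tau(z)=(1-\zeta)z+o(1)
$$
uniformly. By Rouch\'e's theorem this function has a zero $z\in U_x$, and
$(s(z),\sigma_s\tau)$ is a pair of the required kind. Distinct triples
$(x,s,\tau)$ give distinct pairs. Therefore $I\ge m\rho-o(m)$, which
contradicts~\eqref{upper} because $\chi(C)>0$.
\end{proof}

\section{Proof of the main theorem.}

It remains to combine the last two sections.

\begin{mainagain}
  Let $C_1$ and $C_2$ be smooth projective complex curves of genus at
  least $2$, not both definable over $\Qb$. There is an $\varepsilon>0$
  such that every irreducible curve $Z\subset C_1\times C_2$ satisfies
  $$
  K_{C_1\times C_2}\cdot Z\le(2-\varepsilon)(2g(Z)-2),
  $$
  with finitely many exceptions. The normalisation of each exception is
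  a finite unramified cover of both factors.
\end{mainagain}

\begin{proof}
The fibres of the projections satisfy the inequality for
$\varepsilon\le1$. For any other curve, with normalisation $Y$, the
inequality reads $r(Y)\ge\varepsilon$. It is enough to find an
$\varepsilon$ for which it fails for only finitely many curves, since we
can then decrease $\varepsilon$ until all of these have $r(Y)=0$. Suppose
that there is no such $\varepsilon$. Then there are pairwise distinct
curves $Z_n$ whose normalisations $Y_n$ satisfy $r(Y_n)\to0$.

By~\eqref{mean} we can choose $y_n\in Y_n$ with $\Psi(y_n)\to0$.
Lemma~\ref{limit} gives an automorphism of $\D$ carrying $\nu_1$ to
$\nu_2$. After changing the uniformisation of $C_2$, we may assume that
$\nu_1=\nu_2$ on $\D$. This differential is non-zero by the choice of
$\delta$. By Lemma~\ref{discrete} its stabiliser $\Gamma$ is discrete, and
so contains $\Gamma_1$ and $\Gamma_2$ with finite index.

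Choose a normal subgroup $\Gamma'$ of finite index in $\Gamma$, contained
in $\Gamma_1\cap\Gamma_2$. Put $C=\D/\Gamma'$ and $G=\Gamma/\Gamma'$. Let
$Y_n'$ be a connected component of the pullback of $Y_n$ under the
unramified cover $C\times C\to C_1\times C_2$. It is a correspondence from
$C$ to itself. As a correspondence between $C_1$ and $C_2$ it has
$r(Y_n')=r(Y_n)$, so the mean of $\Psi$ on $Y_n'$ tends to $0$.

For each $\eta>0$ there is an $\eta'>0$, independent of $n$, such that every
$y\in Y_n'$ with $\Psi(y)\le\eta'$ is $\eta$-good. Otherwise we could apply
Lemma~\ref{limit} to a sequence of points which are not $\eta$-good, using
lifts of the maps to $C$ that send $0$ into a compact fundamental set for
$\Gamma'$. The limits would satisfy $A_2A_1^{-1}\in\Gamma$, a
contradiction.

By Markov's inequality, the proportion of $\eta$-good points of $Y_n'$
therefore tends to $1$ for each fixed $\eta$. The same is then true for
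some sequence $\eta_n\to0$. By Proposition~\ref{rigid}, for large $n$ the
curve $Y_n'$ maps onto the graph of an element of $G$. Thus $Z_n$ is the
image of one of these finitely many graphs, whereas the $Z_n$ are pairwise
distinct.
\end{proof}

\begin{coroneagain}
  Two curves of genus at least $2$, not both definable over $\Qb$, have
  common covers $Y$ with $r(Y)$ arbitrarily small if and only if they are
  commensurable.
\end{coroneagain}

\begin{proof}
A common unramified cover has $r=0$. Conversely, suppose that
$r(Y)<\varepsilon$, with $\varepsilon$ as in Theorem~\ref{main}. The
normalisation $Y_0$ of the image of $Y$ in $C_1\times C_2$ satisfies
$r(Y_0)\le r(Y)<\varepsilon$. It is therefore unramified over both curves.
\end{proof}

\begin{cortwoagain}
  Let $X$ be a product of $k\ge2$ curves of genus at least $2$. If
  $a(X)=k$, then every factor is definable over $\Qb$.
\end{cortwoagain}

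\begin{proof}
Suppose that $C_1$ is not definable over $\Qb$, and take
$\varepsilon\le1$ as in Theorem~\ref{main} for $C_1\times C_2$. Let
$Z\subset X$ be a curve which is not contained in the preimage of the
exceptional curves. Let $Y$ be its normalisation, and let $m_i\ge0$ be the
degrees of its projections. Then
$m_1\chi_1+m_2\chi_2\le(2-\varepsilon)\chi(Y)$, and $m_i\chi_i\le\chi(Y)$
for the other factors. Hence $a(X)\le k-\varepsilon$.
\end{proof}

The hypothesis of Theorem~\ref{main} cannot be dropped, since the square of
a curve uniformised by an arithmetic lattice contains infinitely many
unramified correspondences. We do not know whether
Corollary~\ref{cor_comm} holds for the countably many pairs of curves
defined over $\Qb$. All their Kodaira--Spencer classes vanish, so the method
gives no information about them. Nor does Theorem~\ref{explicit} determine
$a(X)$ for a very general product: it leaves open whether the term
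$1/(3g-3)$ can be removed.

\begin{thebibliography}{99}

\bibitem{ACG}
P.~Autissier, A.~Chambert-Loir and C.~Gasbarri,
On the canonical degrees of curves in varieties of general type,
{\it Geom. Funct. Anal.} {\bf 22} (2012), 1051--1061.

\bibitem{BT}
F.~Bogomolov and Yu.~Tschinkel,
Unramified correspondences,
in {\it Algebraic number theory and algebraic geometry},
Contemp. Math. {\bf 300}, Amer. Math. Soc., 2002, 17--25.

\bibitem{Clemens}
H.~Clemens,
Curves on generic hypersurfaces,
{\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 19} (1986), 629--636.

\bibitem{Ein}
L.~Ein,
Subvarieties of generic complete intersections,
{\it Invent. Math.} {\bf 94} (1988), 163--169.

\bibitem{EL}
L.~Ein and R.~Lazarsfeld,
Stability and restrictions of Picard bundles, with an application to the
normal bundles of elliptic curves,
in {\it Complex projective geometry},
London Math. Soc. Lecture Note Ser. {\bf 179}, 1992, 149--156.

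\bibitem{KM}
J.~Kahn and V.~Markovi\'c,
The good pants homology and the Ehrenpreis conjecture,
{\it Ann. of Math.} {\bf 182} (2015), 1--72.

\bibitem{Kobayashi}
S.~Kobayashi,
{\it Differential geometry of complex vector bundles},
Princeton University Press, 1987.

\bibitem{Lazarsfeld}
R.~Lazarsfeld,
{\it Positivity in algebraic geometry II},
Springer, 2004.

\bibitem{Markovic}
V.~Markovi\'c,
Unramified correspondences and virtual properties of mapping class groups,
{\it Bull. London Math. Soc.} {\bf 54} (2022).

\bibitem{Miyaoka}
Y.~Miyaoka,
The orbibundle Miyaoka--Yau--Sakai inequality and an effective
Bogomolov--McQuillan theorem,
{\it Publ. Res. Inst. Math. Sci.} {\bf 44} (2008), 403--417.

\bibitem{Mochizuki}
S.~Mochizuki,
Correspondences on hyperbolic curves,
{\it J. Pure Appl. Algebra} {\bf 131} (1998), 227--244.

\bibitem{Vojta}
P.~Vojta,
{\it Diophantine approximations and value distribution theory},
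Lecture Notes in Math. {\bf 1239}, Springer, 1987.

\bibitem{Yamanoi}
K.~Yamanoi,
Holomorphic curves in algebraic varieties of maximal Albanese dimension,
{\it Internat. J. Math.} {\bf 26} (2015).

\end{thebibliography}

\end{document}
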